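# Any bias selects the phase: Ising Glauber dynamics on regular trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Glauber dynamics for the zero-field Ising model on the $d$-regular tree, started from i.i.d. spins with any density $p>1/2$ of pluses, converges to the plus phase. This holds for every $d\ge3$ and every positive temperature. The threshold $1/2$ was conjectured by Caputo and Martinelli in 2004.

## 1. Results

Let $T$ be the $d$-regular tree, $d\ge3$. Fix $0<\beta<\infty$ and an external field $h$. In Glauber dynamics, each spin $x_v\in\{\pm1\}$ is resampled at rate one with mean
$$\tau_v(x)=\tanh\Big(h+\beta\sum_{w\sim v}x_w\Big).$$
Let $P_t$ be the semigroup and $\mu^\pm$ the maximal and minimal Gibbs measures. Let $\nu^p$ be the product measure with density $p$ of pluses, and put $\nu_t=\nu^pP_t$.

**Previous work.** Whether a small initial bias selects the phase is a basic question about phase ordering. A lattice version appears in Liggett [7, Ch. IV, Open Problem 7].

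- On trees, Caputo and Martinelli [1] proved convergence to $\mu^+$ for $p$ close to $1$. For a given $p>1/2$, they proved it when the degree and $\beta$ are large in terms of $p$. They wrote: "We believe that in the case $h=0$, convergence to the plus phase should occur as soon as $p>\frac12$."
- On random regular graphs, Gheissari–Sly–Sohn [2], Li–Sly [3] and Paliy–Sohn [4] proved rapid phase ordering. These results require $d\ge7$ or larger, $\beta$ well above the critical point, and a bias exceeding a positive constant that depends on $d$ and $\beta$.
- Galanis and Štefankovič [5] cover all degrees and all low temperatures, but start from all plus or all minus.
- On $\mathbb Z^2$, Gheissari and Sly [6] treat $p$ close to $1$.

We obtain the sharp threshold, with no restriction on degree or positive temperature.

**Theorem 1.** *Let $d\ge3$, $0<\beta<\infty$, $h=0$ and $p>1/2$. Then $\nu^pP_t\Rightarrow\mu^+$. Moreover, $P_tF\to\mu^+[F]$ in $L^1(\nu^p)$ for every local function $F$.*

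Let $\beta_c=\operatorname{artanh}\frac1{d-1}$. For $\beta>\beta_c$, let $h_c(\beta)>0$ be the critical field for phase coexistence.

**Theorem 2.** *If $\beta>\beta_c$ and $|h|<h_c(\beta)$, there is $p_c$ such that $\nu^pP_t\Rightarrow\mu^+$ for $p>p_c$ and $\nu^pP_t\Rightarrow\mu^-$ for $p<p_c$.*

**Corollary 3.** *Let $h=0$, $d\ge7$, and let $\beta$ be sufficiently large in terms of $d$ alone. Fix any $p>1/2$. With high probability over a random $d$-regular graph on $n$ vertices, the following holds for all $C\log n\le t\le e^{n/C}$. The law at time $t$, started from $\nu^p$, is within $o(1)$ in total variation of the Ising measure conditioned on nonnegative magnetization.*

*Proof.* By [2, Theorem 1], there are $\epsilon_0(d)<1$ and $\beta_0(d)$ such that, for $\beta>\beta_0$ and fixed $\epsilon>\epsilon_0$, this conclusion holds from every configuration of magnetization at least $\epsilon$. Take $\beta$ so large that also $\mu^+[x_o]>\epsilon>\epsilon_0$ for some $\epsilon$. At a fixed time $t$, the magnetization converges in probability to $\nu_t[x_o]$. By Theorem 1 this exceeds $\epsilon$ for large $t$. ∎

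**Scope.** We work on the homogeneous tree, whereas [1] uses the rooted one. In their parameter ranges, Caputo and Martinelli also obtain a rate and almost sure convergence in the initial condition. We claim neither. Positive temperature is necessary, since the statement fails for $d=3$ and $\beta=\infty$ [13].

**Method.** One step of our proof resembles an argument of Lücke, Heitzig, Koltai, Molkenthin and Winkelmann [8]. There, a union bound makes an edge-count estimate hold for all configurations of a random graph at once. The estimate therefore applies to whatever configuration the dynamics produces, and one can close a differential inequality for a collective variable.

At fixed degree the equation for the magnetization does not close. We apply a standard union bound to the set where two nearby equilibria differ (Section 4). Separately, we close a differential inequality for a weighted average of the logarithm of a spin's influence (Section 3).

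We also borrow the interpolation used in overlap-gap arguments [10, 11], Holley's entropy method (see also [12]), the Helffer–Sjöstrand and Donsker–Varadhan viewpoints, random pinning, and the Bethe Hessian.

## 2. Reduction to three propositions

If $h=0$ and $\beta\le\beta_c$, the Gibbs measure is unique and Theorem 1 follows from monotonicity. From now on assume $\beta>\beta_c$ and $|h|<h_c$.

**Notation.** Fix a vertex $o$. Write $x^w$ for $x$ flipped at $w$, and put $\nabla_vF=\frac12(F|_{x_v=1}-F|_{x_v=-1})$. Let $E_\Lambda$ be Gibbs resampling on a finite set $\Lambda$. The generator is
$$\mathcal L=\sum_v(E_v-I)=\sum_v(\tau_v-x_v)\nabla_v .$$
Constants $c,C>0$ depend only on $d,\beta,h$ unless stated otherwise.

All random fields are $\operatorname{Aut}(T)$-invariant and all constructions are equivariant. Any two vertices are exchanged by an automorphism, so $\mathbb E\,\Phi(u,v)=\mathbb E\,\Phi(v,u)$. We call this *swapping*.

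A *block factor* is an equivariant finite-range function of i.i.d. vertex labels. Let $\mathcal M$ be the weak closure of the laws of increasing $\pm1$-valued block factors of uniform $[0,1]^N$ labels, $N<\infty$.

We have $\nu_t\in\mathcal M$. Indeed, discretize time with step $\epsilon$, and at each step make $x_v$ plus with probability $(1-\epsilon)\mathbf 1\{x_v=1\}+\epsilon(1+\tau_v)/2$. This probability increases with $x$. Now let $\epsilon\to0$.

**Messages.** Put $\theta=\tanh\beta$ and $f(s)=\operatorname{artanh}(\theta\tanh s)$. A *solution* is an array $k_{uv}\in[-\beta,\beta]$, indexed by directed edges, such that
$$k_{uv}=f\Big(h+\sum_{y\ne v}k_{yu}\Big).\tag{1}$$
Sums of this kind run over the neighbours of $u$. Any array, whether or not it is a solution, defines on each edge a law proportional to
$$\exp\Big(\beta x_ux_v+x_u\big(h+\textstyle\sum_{y\ne v}k_{yu}\big)+x_v\big(h+\sum_{w\ne u}k_{wv}\big)\Big).$$
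Let $\rho=\rho_{uv}\in[c,\theta]$ be its correlation coefficient. For a solution, $x_u$ has mean $\tanh(h+\sum_yk_{yu})$ under this law.

There are three constant solutions $k^-<k^\circ<k^+$ [14, Ch. 12]. For each of them $\rho=f'(h+(d-1)k)$. We have $(d-1)\rho<1$ at $k^\pm$ and $(d-1)\rho>1$ at $k^\circ$. Every solution lies between $k^-$ and $k^+$.

Let $x$ have an invariant Gibbs law $\mu$. Iterate (1) $R$ times, starting from $k_{uv}=\beta x_u$, to obtain $k^{(R)}(x)$. These arrays describe the edge laws given the distant spins. By backward martingale convergence they converge almost surely to a solution $k$, the *messages of $\mu$*. It describes the edge laws given the tail $\sigma$-field.

If $\mu\in\mathcal M$, a diagonal argument gives increasing block factors $(X^n,k^{(R_n)}(X^n))$ converging in law to $(x,k)$.

For a bounded field $V$ on the vertices, define
$$(HV)_u=V_u-\sum_{v\sim u}\frac{\rho_{uv}}{1-\rho_{uv}^2}(V_v-\rho_{uv}V_u),\qquad \mathcal H(V)=\mathbb E[V_u(HV)_u].$$
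Call $\mu$ **stable** if $\mathcal H(V)\ge0$ for every bounded $V$ that is jointly invariant with $x$.

By Lemma 4 below, all limit points of $\nu_t$ are Gibbs measures. They also lie in $\mathcal M$.

**Proposition A.** *If no limit point of $\nu_t$ is stable, then $\partial_p\nu_t[x_o]\to\infty$.*

**Proposition B.** *A stable Gibbs measure in $\mathcal M$ equals $\mu^+$ or $\mu^-$.*

**Proposition C.** *The measures $\mu^\pm$ are isolated among the Gibbs measures in $\mathcal M$.*

*Proof of Theorems 1 and 2.* The derivative $\partial_p\nu_t[x_o]$ is nonnegative, and its integral over $p$ is at most $2$. By Fatou's lemma and Proposition A, for almost every $p$ some limit point is stable. By Proposition B it is $\mu^+$ or $\mu^-$. The set of limit points of a continuous path in a compact metric space is connected, so Proposition C gives convergence.

Monotonicity in $p$ now gives Theorem 2. When $h=0$, symmetry forces $p_c=1/2$. For $p>1/2$, the monotone coupling with the process started from all plus then has disagreement probability tending to zero at each site. This gives the $L^1$ statement. ∎

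## 3. Proof of Proposition A

### 3.1 Three facts about $\nu_t$

**Lemma 4.** *Put $\epsilon(t)=\|\nu_t-\nu_tE_o\|_{TV}$.*

(a) *For a bounded equivariant family $(F_u)$ and $u\sim v$, we have $\operatorname{Var}_{\nu_t}F_u\le C\nu_t[(F_u-F_v)^2]$.*

(b) *We have $\int_0^\infty\epsilon(t)^2dt<\infty$, and every limit point of $\nu_t$ is Gibbs. Also $\|\nu_t-\nu_tE_{\{v,w\}}\|_{TV}\le C\epsilon(t)$ for all $v,w$.*

(c) *For $t\ge1$ and every event $A$, we have $\nu_t(x^w\in A)\le C\nu_t(A)^{1/2}$.*

*Proof.* (a) The measure $\nu_t$ is a factor of i.i.d. Neighbouring values of such a factor have correlation at most $2\sqrt{d-1}/d<1$ [9].

(b) On a $d$-regular graph with $n$ vertices, the initial relative entropy with respect to the Ising measure is at most $Cn$. It decreases at rate at least
$$\sum_vD(\nu_t\|\nu_tE_v)\ge2\sum_v\|\nu_t-\nu_tE_v\|_{TV}^2.$$
Let the girth tend to infinity and apply Fatou's lemma to obtain the integral bound.

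For local $F$, the function $t\mapsto\nu_t[F-E_vF]$ is Lipschitz and square integrable, so it tends to zero. Hence limit points are Gibbs. The last claim follows from the kernel inequality $E_vE_w\ge cE_{\{v,w\}}$ and Doeblin's contraction.

(c) Let $\sigma$ be the time since a neighbour of $w$ last updated, capped at $1$. Condition on all randomness except the updates at $w$ during $(t-\sigma,t]$. This fixes the other spins at time $t$, and each value at $w$ has conditional probability at least $c\sigma$. Thus $\nu_t(x^w\in A)\le dy+\nu_t(A)/(cy)$ for $0<y\le1$. Optimize over $y$. ∎

### 3.2 The equation for gradients

Call an equivariant family $F=(F_y)$ of continuous functions *regular* if $\sum_vK^{\operatorname{dist}(o,v)}\|\nabla_vF_o\|_\infty<\infty$ for every $K$. By finite speed of propagation, $\mathcal L$ and $P_t$ preserve regularity, locally uniformly in $t$. This justifies the interchanges of sums and derivatives below.

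Write $\mathbf x=(x_y)$ and $g_v=\nabla_vF=\sum_y\nabla_vF_y$. We regard $g$ as a function of the *state* $z=(v,x)$, in which the spin $x_v$ is forgotten. Inside expectations, functions of states are evaluated at $(o,x)$. Put $\lambda_v=1-\tau_v^2$.

We have
$$\nabla_v\mathcal LF=-g_v+\sum_{w\ne v}\nabla_v[(\tau_w-x_w)g_w].$$
Let superscripts $\pm$ indicate that $x_v$ is set to $\pm1$. Since $\nabla_vg_w=\nabla_wg_v$, for every real $\sigma$,
$$\nabla_v[(\tau_w-x_w)g_w]=\frac{1-\sigma x_w}2\big(g_v(x^w)-g_v(x)\big)+\frac{\tau_w^+-\sigma}2g_w^++\frac{\sigma-\tau_w^-}2g_w^-.\tag2$$
Taking $\sigma=\tau_w(x)$ shows that
$$\nabla_v\mathcal LF\ge\mathcal Lg_v-g_v\qquad\text{if }g\ge0.\tag3$$

A different choice makes (2) reversible. Let $\pi$ be the Gibbs law of $(x_v,x_w)$ given all other spins, and set
$$\kappa_{ab}=\pi(a,b)\,\pi(x_v=-a\mid x_w=b)\,\pi(x_w=-b\mid x_v=a).$$
Give the state $(v,x)$ with $x_w=b$ the mass $\pi(x_w=b)\lambda_v$. This mass times $(1-b\tau_w^a)/2$ equals $4\kappa_{ab}$. Using $\tau_w^+\ge\tau_w^-$, and then the same argument with $v,w$ exchanged, we get
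$$\max(\kappa_{++},\kappa_{--})\le\min(\kappa_{+-},\kappa_{-+}).$$
The inequality is strict if $v\sim w$. Otherwise all four numbers agree. Let $\kappa$ be the midpoint of the two sides.

Choose $\sigma$ so that the mass times the first coefficient in (2) is $4\kappa$. The mass times the coefficient of $g_w^a$ is then $4ab(\kappa-\kappa_{ab})\ge0$. Thus the coefficients are rates satisfying detailed balance on the four states attached to $\{v,w\}$. We obtain
$$\nabla\mathcal LF=\mathcal Ag,\qquad \mathcal Ag(z)=\sum_{z'}\gamma(z,z')\big(g(z')-g(z)\big)+W(z)g(z),$$
where $W$ is local.

From $(v,x)$ there are two kinds of moves *via $w$*. One flips $x_w$. The other, available only if $w\sim v$, jumps to $(w,x^\pm)$. All these rates lie in $[c,C]$. If $w\not\sim v$, the flip rate is that of $\mathcal L$.

For an antisymmetric function $\Theta(z,z')$, put
$$\Theta_{vw}=\lambda_v\sum_{z'\text{ via }w}\gamma(z,z')\Theta(z,z'),\qquad z=(v,x).$$
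Detailed balance gives $E_{\{v,w\}}[\Theta_{vw}+\Theta_{wv}]=0$. By swapping, every invariant $\nu$ satisfies
$$2\nu[\Theta_{ow}]=(\nu-\nu E_{\{o,w\}})[\Theta_{ow}+\Theta_{wo}].\tag4$$
For an invariant Gibbs measure $\mu$ the right side vanishes. Apply this to $\Theta=\frac12(\psi+\psi')(g'-g)$, where primes denote values at $z'$:
$$q_\mu(\psi,g):=-\mu[\lambda\psi\mathcal Ag]=\mu\Big[\frac\lambda2\sum_{z'}\gamma\,(\psi'-\psi)(g'-g)-\lambda W\psi g\Big].\tag5$$

### 3.3 Instability gives a test function

**Lemma 5.** *If an invariant Gibbs measure $\mu$ is not stable, then $q_\mu(\psi,\psi)<0$ for some local $\psi>0$.*

*Proof.* Suppose there is no such $\psi$. We show that $\mu$ is stable. By (5), taking absolute values does not increase $q_\mu(\psi,\psi)$. Hence $q_\mu(\psi,\psi)\ge0$ for all local $\psi$. By freezing distant spins and dominated convergence, this extends to $\psi=\nabla F$ with $F$ regular.

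*Step 1: a positive form.* Put $(F,G)=\mu[\lambda\nabla F\nabla G]$ and $|F|^2=(F,F)$. The form $(F,\mathcal LG)=-q_\mu(\nabla F,\nabla G)$ is symmetric and negative semidefinite. Therefore $|P_tF|$ is nonincreasing and $(F,P_tF)=|P_{t/2}F|^2$.

Call a local family $U$ *balanced* if $E_BU_o=0$ for some ball $B$ around $o$. For such $U$, put $[U,F]=\sum_y\mu[U_oF_y]$.

Telescoping over the spins in $B$ gives $|[U,F]|\le C_U|F|$. Reversibility and swapping give $[U,\mathcal LF]=-(U,F)$. Thus
$$[U,U]=[U,P_tU]+\int_0^t|P_{s/2}U|^2ds\ge-C_U|P_tU|+t|P_tU|^2\ge-\frac{C_U^2}{4t}.$$
Letting $t\to\infty$ shows that the symmetric form $[\cdot,\cdot]$ is positive semidefinite on balanced families.

*Step 2: pinning.* Let $\Xi\subset T$ be an independent Bernoulli set of density $\alpha\in(0,1)$. Put
$$\Phi_y=\mathbb E_\Xi\,E_{B_R(y)\setminus\Xi}\,x_y,\qquad U=\mathbf x-\Phi,\qquad \Sigma_R=[U,\mathbf x].$$
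Then $U$ is balanced and $\Phi_y$ is increasing. Also, $\mu[U_oF_y]$ is the mean covariance of $x_o$ and $F_y$ given the spins outside $B_R(o)\setminus\Xi$. The FKG inequality therefore gives $[U,U]\le\Sigma_R$.

For $w\in B_R(o)$, the conditional covariance of $x_o$ and $x_w$ is at most the regression slope of $x_o$ on $x_w$. That slope is the gradient of the conditional mean when $w$ is pinned. Hence $\mu[\nabla_w\Phi_o]\ge\alpha\,\mu[U_ox_w]$.

The family $U'=-\mathcal L\mathbf x$ is balanced, and summing over $w$ gives
$$[U,U']=(U,\mathbf x)\le1-c\alpha\Sigma_R.$$
Cauchy–Schwarz yields $(c\alpha\Sigma_R-1)_+^2\le C\Sigma_R$. Thus $\sup_R\Sigma_R<\infty$.

*Step 3: stability.* As $R\to\infty$, the conditional laws converge. Let $\rho^\alpha$ be the limiting edge correlations, set to zero on edges meeting $\Xi$. Correlations multiply along paths, and unpinned spins have variance at least $c$. By Fatou's lemma,
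$$Y_u=\sum_y\ \prod_{e\text{ on the path from }u\text{ to }y}\rho_e^\alpha<\infty\quad\text{a.s.}$$
Define $H^\alpha$ and $\mathcal H^\alpha$ using $\rho^\alpha$. Splitting this sum into branches gives $H^\alpha Y=1$. The inequality $2V_uV_v\le V_u^2Y_v/Y_u+V_v^2Y_u/Y_v$ and swapping then give
$$\mathcal H^\alpha(V)\ge\mathbb E[V_u^2/Y_u]\ge0.$$

When $\Xi$ misses $B_r(o)$, the limiting conditioning $\sigma$-field lies between the tail and the $\sigma$-field of the spins outside $B_r(o)$. Hence $\rho^\alpha\to\rho$ in probability as $\alpha\to0$. So $\mathcal H(V)\ge0$. ∎

### 3.4 Growth of the influence

Let $g^r=\nabla P_r\mathbf x$. This is the expected number of disagreements at time $r$ caused by one initial disagreement in the monotone coupling. So $e^{-r}\le g^r\le e^{dr}$. Also $g^0=1$ and $\partial_rg^r=\mathcal Ag^r$. Russo's formula and (3) give
$$\tfrac12\partial_p\nu_t[x_o]=\nu_0[g^t]\ge e^{-s}\nu_s[g^{t-s}].\tag6$$

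Assume that no limit point is stable. By Lemma 5 and compactness, there are finitely many local $\psi_i>0$ and $s_0\ge1$ such that the functions
$$Q_i(s)=\nu_s[\lambda\psi_i\mathcal A\psi_i]$$
satisfy $\max_iQ_i(s)\ge c$ for $s\ge s_0$. In this subsection, constants may depend on these choices.

Put $\phi_i=\lambda\psi_i^2$. Choose $\alpha_i(s)$ proportional to $Q_i(s)_+^2$, normalized so that $\phi=\sum\alpha_i\phi_i$ has $\nu_s[\phi]=1$. The $\alpha_i$ are bounded and $C^1$, and $\sum\alpha_iQ_i\ge c$. Since all limit points are Gibbs, $\alpha_i'(s)\to0$.

Let $B$ be a ball containing the neighbours of $o$ and all sites on which the $\psi_i(o,\cdot)$ depend. Fix $t$, and write $g=g^{t-s}$, $\ell=\log g$ and $\bar\ell=\ell-\nu_s[\ell]$.

*Step 1: oscillation of $\ell$.* Put $\Delta_w=\ell(o,x^w)-\ell(o,x)$ and
$$I(s)=\nu_s\Big[\sum_{w\in B}e^{\Delta_w}+\sum_{v\sim o}g_v/g_o\Big].$$
We have
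$$-\frac d{ds}\nu_s[\ell]=\nu_s[\mathcal Ag/g-\mathcal L\ell]\ge cI(s)-C.$$
Indeed, a flip outside $B$ contributes a nonnegative multiple of $e^{\Delta_w}-1-\Delta_w$. A flip in $B$ contributes at least $ce^{\Delta_w}-C$. The jumps contribute at least $c\sum_vg_v/g_o-C$. Since $\log g^t\le d\cdot t$, it follows that $\int_0^tI\le Ct$.

Lemma 4(a) and swapping give $\nu_s[\bar\ell^{\,2}]\le CI$. For $w\in B$, Markov's inequality gives $\nu_s(\Delta_w>y)\le Ie^{-y}$. Lemma 4(c) then gives $\nu_s(\Delta_w<-y)\le C\sqrt I\,e^{-y/2}$. Hence, for $s\ge1$ and $w\in B$,
$$\nu_s\big[\bar\ell(o,x)^2+\bar\ell(o,x^w)^2\big]\le C(1+I(s)).\tag7$$

*Step 2: a closed inequality.* Fix $i$ and write $\psi=\psi_i$. Put $\varphi=\bar\ell-\log\psi$ and $\Theta=\psi\psi'(\varphi'-\varphi)$. The inequality $e^y\ge1+y$ gives
$$\phi_i\,\mathcal Ag/g\ge\lambda\psi\mathcal A\psi+\sum_{w\ne o}\Theta_{ow}.$$
For $w\notin B$, we have exactly $\Theta_{ow}=(E_w-I)(\phi_i\bar\ell)$.

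For $w\in B\setminus\{o\}$, both of these functions have $\nu_s$-mean $O(\sqrt{\epsilon(s)(1+I(s))})$. This follows from (4), (7), Lemma 4(b) and Cauchy–Schwarz. Therefore
$$\nu_s[\mathcal L(\phi_i\bar\ell)-\phi_i\mathcal Ag/g]\le-Q_i(s)+C\sqrt{\epsilon(s)(1+I(s))}.$$

Our collective variable is $J(s)=\nu_s[\phi\ell]$. Because $\nu_s[\phi]\equiv1$, we may replace $\ell$ by $\bar\ell$ in the formula for $J'(s)$. We obtain
$$J'(s)\le-c+C\Big(\sqrt{\epsilon(s)}+\sum_i|\alpha_i'(s)|\Big)\sqrt{1+I(s)}.$$
By Cauchy–Schwarz, the last term integrates over $[s_0,t]$ to $o(t)$. Since $J(t)=0$, we get $J(s_0)\ge ct-o(t)$.

Jensen's inequality gives $\nu_{s_0}[g^{t-s_0}]\ge ce^{J(s_0)}$. Now (6) proves Proposition A. ∎

## 4. Nearby solutions

Consider three arrays $k^0,k^1,k^2$, and compute $\rho$ from $k^0$. Put
$$D_{uv}=\max_{i,j}|k^i_{uv}-k^j_{uv}|.$$
Let $M_u$ and $S_u$ be the largest and second largest of $(D_{yu})_{y\sim u}$. Let $S_u^{ij}$ be the second largest of $(|k^i_{yu}-k^j_{yu}|)_{y\sim u}$.

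We use coordinates in which transmission along an edge is exactly linear. With $K_u=h+\sum_yk^0_{yu}$, set
$$\Gamma_u(s)=\cosh K_u\,\big(\tanh(K_u+s)-\tanh K_u\big),$$
$$b_{uv}=\Gamma_v(k^1_{uv}-k^0_{uv})-\Gamma_v(k^2_{uv}-k^0_{uv}),\qquad r_{uv}=b_{uv}/\rho-\sum_{y\ne v}b_{yu}.$$
Note that $|b_{uv}|\asymp|t_{uv}|$, where $t=k^1-k^2$.

Fix $0<\eta<1<L$. Let $\chi(m)$ equal $1$ for $m\le\eta e^{-L}$, equal $0$ for $m\ge\eta$, and be affine in $\log m$ in between. Write $\chi_u=\chi(M_u)$. The constants $c,C$ do not depend on $\eta$ or $L$.

### 4.1 Deterministic estimates

Suppose all three arrays are solutions. Tilting the edge law of $k^0$ by $e^{sx_u}$ shifts the standardized mean at $u$ by $\Gamma_u(s)$. It shifts the standardized mean at $v$ by $\rho\Gamma_u(s)$. Thus
$$\Gamma_v(k^j_{uv}-k^0_{uv})=\rho\,\Gamma_u\Big(\sum_{y\ne v}(k^j_{yu}-k^0_{yu})\Big).\tag8$$
Since $|\Gamma_u(\sum s_i)-\sum\Gamma_u(s_i)|\le C\sum_{i<j}|s_is_j|$, it follows that
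$$|r_{uv}|\le CM_uS_u,\qquad |r_{uv}b_{vu}|\le CM_uS_u^2.\tag9$$

On the relevant range, $c\le f'\le\theta$. Hence $D_{uv}\le dM_u$ and
$$D_{uv}\le\theta M_u+dS_u.\tag{10}$$
Write $S=S_u+S_v$. For a small constant $c_0>0$,
$$M_v\le M_u\ \Rightarrow\ D_{vu}\le CS,\qquad M_v\le c_0M_u\ \Rightarrow\ M_u\le CS.\tag{11}$$
For the first implication, suppose $D_{vu}>S_u$. Then $D_{vu}=M_u\ge M_v$, and (10) gives $D_{vu}\le\theta D_{vu}+dS_v$. For the second, $D_{vu}\le dM_v<M_u$, so the largest input at $u$ does not come from $v$. Hence $c_0M_u\ge D_{uv}\ge c(M_u-dS_u)$.

If $M_v\le c_0M_u$, then (11) and $M_v\log(M_u/M_v)\le M_u$ give
$$|\chi_v-\chi_u|\,(D_{uv}+D_{vu})\le CS/L.\tag{12}$$
Together with the first part of (11), this shows that in all cases
$$(\chi_v-\chi_u)_+D_{vu}\le CS/L.\tag{13}$$

Finally,
$$S_u^{12}\le C\max_{v\sim u}\min(|t_{uv}|,|t_{vu}|).\tag{14}$$
To see this, let $s=\sum_vt_{vu}$, so that $|t_{uv}|\asymp|s-t_{vu}|$. Suppose each $t_{vu}$ is within $a$ of $0$ or of $s$. If at most one exceeds $a$ in absolute value, then $S_u^{12}\le a$. Otherwise, summing gives $|s|\le da$, and so $S_u^{12}\le(d+1)a$.

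### 4.2 A lower bound on the flux

For an invariant triple and an edge $uv$, define
$$\mathcal T=\mathbb ES_u^2,\qquad\mathcal F=\mathbb E\big[\,|\chi_u^2-\chi_v^2|\,b_{uv}b_{vu}/\rho\,\big].$$
We call $\mathcal F$ the flux. For solutions, iterating (10) gives $M_u\le2\beta\theta^j+d\sum_{y\in B_j(u)}S_y$. Therefore
$$\mathbb P(M_u\ge m)\le C_m\mathcal T\qquad(m>0).\tag{15}$$

**Lemma 6.** *There is $\delta_0(\eta,L)>0$ with the following property. If a triple of solutions is a weak limit of block factors and $\mathbb EM_u^2\le\delta_0$, then*
$$c\,\mathbb E[(S_u^{12})^2;\,M_u\ge\eta]\le\mathcal F+C\mathcal T/L.$$

*Proof. Step 1: the union bound.* Fix $\epsilon\in(0,1)$. In the $d$-regular configuration model on $n$ vertices, a given set of $s\le n/4$ vertices spans at least $j$ edges with probability at most $\binom{ds}j(2s/n)^j$. So the expected number of $s$-sets spanning more than $(1+\epsilon)s$ edges is at most $(C(s/n)^\epsilon)^s$.

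Hence, for some $\alpha(\epsilon)>0$, with high probability there is no such set of size at most $\alpha n$. Run a block factor on this graph, let $n\to\infty$, and integrate over level sets. We obtain
$$\tfrac d2\,\mathbb E\min(\varphi_u,\varphi_v)\le(1+\epsilon)\,\mathbb E\varphi_u\tag{16}$$
for every bounded block factor $\varphi\ge0$ with $\mathbb P(\varphi_u>0)<\alpha$.

Choose $\delta_0$ so small that $\mathbb P(M_u\ge\eta e^{-L})<\alpha$. Then (16) passes to continuous nonnegative functions of the messages entering $u$ that vanish when $M_u\le\eta e^{-L}$. It also passes to bounded increasing limits of such functions.

*Step 2: relative entropy.* Let $J_u$ and $J_{uv}$ be the symmetrized relative entropies between the vertex laws, and between the edge laws, of $k^1$ and $k^2$. Let $m_u^j$ be the vertex means, and put $j_{vu}=t_{vu}(m_u^1-m_u^2)$. Then
$$J_u=\sum_vj_{vu},\qquad J_{uv}=J_u+J_v-j_{uv}-j_{vu}.$$
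The chain rule gives $J_{uv}\ge J_v+ct_{uv}^2$, and likewise with $u,v$ exchanged. With $n_{uv}=\min(t_{uv}^2,t_{vu}^2)$, we get
$$j_{uv}+j_{vu}\le\min(J_u,J_v)-c\,n_{uv}.$$

For $0<y<1$, let $\Lambda=\{u:\chi_u^2<y\}$. Split $\mathbb E[J_u;u\in\Lambda]$ into the contributions of internal edges and boundary edges. Applying (16) to $\varphi_u=J_u\mathbf 1\{u\in\Lambda\}$ gives
$$c\,\mathbb E[n_{uv};\,u,v\in\Lambda]\le\mathbb E[j_{vu};\,u\in\Lambda,v\notin\Lambda]+C\epsilon\,\mathbb P(M_u\ge\eta e^{-L}).$$

By (8) and Taylor's formula,
$$m_u^1-m_u^2=\frac{b_{uv}}{\rho\cosh K_u}+O(D_{vu}),\qquad b_{vu}=\frac{t_{vu}}{\cosh K_u}+O(D_{vu}^2).$$
Thus $j_{vu}=b_{uv}b_{vu}/\rho+O(D_{vu}^2)$. Also $n_{uv}\le D_{vu}^2$. Using (15), we obtain
$$c\,\mathbb E[n_{uv};M_u\ge\eta]\le\mathbb E\big[b_{uv}b_{vu}/\rho+CD_{vu}^2;\ \chi_u^2<y\le\chi_v^2\big]+C_{\eta,L}\,\epsilon\,\mathcal T.$$

Integrate over $y$. The first term becomes $\mathcal F/2$. The second is at most $C\mathcal T/L$, by (11) and (13). Choose $\epsilon$ with $C_{\eta,L}\,\epsilon\le1/L$, and apply (14). ∎

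### 4.3 Proof of Proposition C

Let $\mu\in\mathcal M$ be a Gibbs measure with messages $k$, and use the triple $(k^+,k,k^+)$. Since $k\le k^+$,
$$\mathbb EM_u^2\le C(\mu^+[x_o]-\mu[x_o]).$$
So Lemma 6 applies when $\mu$ is close enough to $\mu^+$.

Here $S_u=S_u^{12}$, and (13) gives $\mathcal F\le C\,\mathbb EM_u^2/L$. Because $(d-1)\rho<1$, the definition of $r$ gives $\mathbb Eb_{uv}^2\le C\,\mathbb Er_{uv}^2$. By (9) and Lemma 6,
$$\mathbb EM_u^2\le C\,\mathbb E[M_u^2S_u^2]\le C(\eta^2+1/L)\,\mathbb EM_u^2.$$
For small $\eta$ and large $L$ this forces $k=k^+$, and so $\mu=\mu^+$. The same proof applies to $\mu^-$. ∎

## 5. Proof of Proposition B

Let $\mu\in\mathcal M$ be a stable Gibbs measure with messages $k$. If $k$ is a constant, then
$$0\le\mathcal H(1)=\frac{1-(d-1)\rho}{1+\rho}.$$
This excludes $k^\circ$, so $\mu$ is $\mu^+$ or $\mu^-$.

Suppose instead that $\operatorname{Var}k_{uv}>0$. We construct three nearby copies of $k$ and show that stability makes their flux too small for Lemma 6.

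### Step 1: three copies and a decomposition of variance

Take the increasing block factors approximating $(x,k)$ from Section 2. Run three copies as follows. Independently for each coordinate of each label, all copies share that coordinate with probability $s$. Otherwise they use three independent values.

The resulting triple $(k^0,k^1,k^2)$ is exchangeable. As $s$ goes from $0$ to $1$, the quantity $\mathbb E(k^0_{uv}-k^1_{uv})^2$ moves continuously from $2\operatorname{Var}k^0_{uv}$ to $0$. At each late stage $n$ of the approximation, choose $s$ to make it equal to a fixed small $\delta>0$ with $3d\delta\le\delta_0(\eta,L)$.

Along a subsequence, the triple converges in law to a triple of solutions. The symbols $\mathcal T$, $\mathcal F$ and
$$\mathcal N=\mathbb E[M_uS_u^2]\le C\mathcal T$$
refer to this limit. By (15), $\mathcal T>0$.

We now work at stage $n$, and write $X\lesssim Y$ for $\limsup_nX\le CY$. Any inequality between continuous local functions that holds for solutions also holds at stage $n$, up to an error tending to zero in $L^2$. We use Section 4.1 in this way.

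Order the label coordinates by independent uniform marks. Let $\mathcal G$ be generated by these marks, the set of shared coordinates, and the labels of copy $0$. Write
$$\langle F,G\rangle=\operatorname{Cov}(F,G\mid\mathcal G),\qquad\|F\|^2=\langle F,F\rangle.$$
The correlations $\rho$ are $\mathcal G$-measurable. Exchanging copies $1$ and $2$ shows that $b_{uv}$ and $\chi_vb_{uv}$ have conditional mean zero.

Given $\mathcal G$, reveal the remaining coordinates in order. For local $F$ and $\Lambda\subset T$, let $\Pi_\Lambda F$ be the sum of the martingale differences of $F$ at coordinates located in $\Lambda$. These maps are orthogonal projections, additive over disjoint sets.

Let $\Pi_{uv}$ correspond to the half-tree on the $v$ side of the edge $uv$. Then
$$\Pi_{uv}+\Pi_{vu}=\Pi_T=\Pi_{\{u\}}+\sum_{v\sim u}\Pi_{uv}.$$

We need one consequence of monotonicity. Suppose $|F(\omega)-F(\omega')|\le G(\omega)-G(\omega')$ whenever the remaining coordinates satisfy $\omega\ge\omega'$. Then
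$$\|\Pi_\Lambda F\|\le\|\Pi_\Lambda G\|.\tag{17}$$
This follows by applying $\operatorname{Var}X=\frac12\mathbb E(X-X')^2$ to each martingale difference.

### Step 2: what stability gives

We claim that
$$\mathbb E\|\Pi_{uv}b_{uv}\|^2+\mathbb E\min(\|b_{uv}\|^2,\|b_{vu}\|^2)\lesssim\mathcal N.\tag{18}$$

Put $A_u=\sum_yb_{yu}$. By the definition of $r$,
$$Z_{uv}:=A_u-\rho A_v=\frac{1-\rho^2}\rho\,b_{uv}-r_{uv}+\rho\,r_{vu}.\tag{19}$$
Hence $(HA)_u=\sum_v\frac\rho{1-\rho^2}(r_{vu}-\rho r_{uv})$. Swapping and (9) give
$$\mathcal H(A)=d\,\mathbb E\Big[\frac\rho{1-\rho^2}\,r_{uv}Z_{vu}\Big]\lesssim\mathcal N.$$

We bound $\mathcal H(A)$ from below in two ways. First, its edge term is
$$\frac{\rho^2A_u^2-2\rho A_uA_v+\rho^2A_v^2}{1-\rho^2}=\frac{Z_{uv}^2}{1-\rho^2}-A_u^2=\frac{Z_{vu}^2}{1-\rho^2}-A_v^2.$$
Use the middle expression on the range of $\Pi_{uv}$ and the last on the range of $\Pi_{vu}$. This gives
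$$\mathcal H(A)=\mathbb E\|\Pi_{\{u\}}A_u\|^2+d\,\mathbb E\frac{\|\Pi_{uv}Z_{uv}\|^2}{1-\rho^2}.$$
Thus $\mathbb E\|\Pi_{uv}Z_{uv}\|^2\lesssim\mathcal N$.

Second, put $V_u=\|A_u\|$ and $\Delta=V_uV_v-\langle A_u,A_v\rangle\ge0$. Stability, applied to joint subsequential limits of $V$ and copy $0$, gives $\liminf_n\mathcal H(V)\ge0$. Since
$$\mathcal H(A)-\mathcal H(V)=d\,\mathbb E\frac{\rho\,\Delta}{1-\rho^2},$$
we get $\mathbb E\Delta\lesssim\mathcal N$.

Let $e$ be the unit vector along the longer of $A_u$ and $A_v$; if both vanish, the next display is trivial. The shorter vector lies within $\sqrt{2\Delta}$ of the line $\mathbb Re$. Hence so do $Z_{uv}$ and $Z_{vu}$. One of $\|\Pi_{uv}e\|^2$ and $\|\Pi_{vu}e\|^2$ is at least $1/2$. Therefore
$$\min(\|Z_{uv}\|,\|Z_{vu}\|)\le C\big(\|\Pi_{uv}Z_{uv}\|+\|\Pi_{vu}Z_{vu}\|+\sqrt\Delta\big).$$
With (19) and $\mathbb Er_{uv}^2\lesssim\mathcal N$, this proves (18).

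On each edge, at least two of the three pairs of copies differ by at least $D/2$. Any two edges have such a pair in common, so $S_u\le2\max_{i<j}S_u^{ij}$. Exchangeability, (14) and (18) now give
$$\mathcal T\le C\mathcal N\le C\eta\mathcal T+C\,\mathbb E[(S_u^{12})^2;M_u\ge\eta].$$
Put $\zeta=\eta+1/L$. By Lemma 6,
$$c\,\mathcal T\le\mathcal F+C\zeta\mathcal T.\tag{20}$$

### Step 3: one side of each edge carries little variance

If $\|b_{uv}\|<\|b_{vu}\|$, put $\sigma_{uv}=1$ and $\Pi^\flat=\Pi_{vu}$. In the opposite case, put $\sigma_{uv}=-1$ and $\Pi^\flat=\Pi_{uv}$. Break ties using the marks, so that $\sigma_{vu}=-\sigma_{uv}$.

Let $\Phi$ be a function of the messages entering $u$ or $v$ that is $K$-Lipschitz in $(k^1,k^2)$. Then
$$\mathbb E\|\Pi^\flat\Phi\|^2\lesssim K^2\mathcal T.\tag{21}$$

To prove this, note that (17) reduces the claim to the individual messages $k^j_e$, $j=1,2$. It also gives $\|\Pi_\Lambda k^j_e\|\le C\|\Pi_\Lambda b_e\|$, because copies $1$ and $2$ use disjoint coordinates. Suppose that $\Pi^\flat=\Pi_{uv}$; the other case is symmetric.

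- If $e=uv$, or $e=yu$ with $y\ne v$, then $\|\Pi^\flat b_e\|\le\|\Pi_eb_e\|$.
- If $e=vu$, then $\|b_e\|$ is the minimum in (18).
- If $e=wv$ with $w\ne u$, then (17) and $f'\ge c$ give
$$\|k^j_{wv}\|\le C\Big\|f\Big(h+\sum_{y\ne u}k^j_{yv}\Big)\Big\|\le C\|b_{vu}\|+o(1).$$

In each case (18) applies. This proves (21).

### Step 4: an upper bound on the flux

Cut off the large differences by setting
$$\tilde b_{uv}=\chi_vb_{uv},\qquad a_{uv}=\sum_{y\ne v}\tilde b_{yu},$$
$$\tilde r_{uv}=\tilde b_{uv}/\rho-a_{uv}=(\chi_v-\chi_u)b_{uv}/\rho+\chi_ur_{uv}.$$
Let $Q_{uv}=\Pi_{uv}-\Pi_{vu}$. At each vertex $u$,
$$-\sum_v\langle Q_{uv}a_{uv},\tilde b_{vu}\rangle\ge\sum_v\big(\|\Pi_{uv}a_{uv}\|^2-\|\Pi_{vu}\tilde b_{vu}\|^2\big).$$
Indeed, on the range of $\Pi_{uw}$, both sides equal $\|\sum_{v\ne w}\tilde b_{vu}\|^2-\sum_{v\ne w}\|\tilde b_{vu}\|^2$. On the range of $\Pi_{\{u\}}$, the left side exceeds the right by $\|\sum_v\tilde b_{vu}\|^2$.

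The quantity $\langle Q_{uv}\tilde b_{uv},\tilde b_{vu}\rangle/\rho$ is antisymmetric in $u,v$, so it has mean zero. Taking expectations and swapping, we find
$$\begin{aligned}\mathbb E\langle Q_{uv}\tilde r_{uv},\tilde b_{vu}\rangle&\ge\mathbb E\big[\|\Pi_{uv}a_{uv}\|^2-\rho^2\|\Pi_{uv}(a_{uv}+\tilde r_{uv})\|^2\big]\\&\ge-C\,\mathbb E\|\Pi_{uv}\tilde r_{uv}\|^2,\end{aligned}\tag{22}$$
where the last step uses $\rho\le\theta<1$.

To estimate $\tilde r_{uv}$, put
$$G=\big(\chi(M_v\vee c_0M_u)-\chi(M_u\vee c_0M_v)\big)\,b_{uv}/\rho.$$
For arbitrary arrays, the two arguments of $\chi$ are comparable, and both are at least $c|b_{uv}|$. Since $|\chi'(m)|\le1/(Lm)$, the function $G$ is $C/L$-Lipschitz and $|G|\le C|b_{uv}|/L$. Similarly, $\tilde b_{vu}$ is $C$-Lipschitz.

When $c_0\le M_v/M_u\le1/c_0$, we have $G=(\chi_v-\chi_u)b_{uv}/\rho$. For solutions, (9), (11) and (12) therefore give
$$|\tilde r_{uv}-G|\le C\zeta(S_u+S_v).$$
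By (21),
$$\mathbb E\|\Pi^\flat\tilde r_{uv}\|^2\lesssim\zeta^2\mathcal T,\qquad\mathbb E\|\Pi^\flat\tilde b_{vu}\|^2\lesssim\mathcal T.$$
We also have $\mathbb E\|\Pi_{uv}\tilde r_{uv}\|^2\lesssim\zeta^2\mathcal T$. Indeed, either $\Pi_{uv}=\Pi^\flat$, or $\|b_{uv}\|$ is the minimum in (18) and $\|G\|\le C\|b_{uv}\|/L$.

Substitute $Q_{uv}=\sigma_{uv}(\Pi_T-2\Pi^\flat)$ into (22). Since $\tilde b_{vu}$ has conditional mean zero, Cauchy–Schwarz gives
$$-\mathbb E[\sigma_{uv}\,\tilde r_{uv}\,\tilde b_{vu}]\lesssim\zeta\mathcal T.$$
By (9), $\mathbb E|\chi_u^2r_{uv}b_{vu}|\lesssim\eta\mathcal T$. Remove this term and symmetrize in $u,v$ to obtain
$$\mathbb E\big[\sigma_{uv}(\chi_u^2-\chi_v^2)\,b_{uv}b_{vu}/\rho\big]\lesssim\zeta\mathcal T.$$

This integrand agrees with that of $\mathcal F$, except when $\sigma_{uv}=1$ and $\chi_v>\chi_u$, or in the symmetric case. By (13) and (18), the resulting error is at most
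$$\frac CL\,\mathbb E\big[(S_u+S_v)|b_{uv}|;\ \sigma_{uv}=1\big]+o(1)\lesssim\mathcal T/L.$$
Hence $\mathcal F\le C\zeta\mathcal T$.

Combining this with (20) gives $\mathcal T\le C(\eta+1/L)\mathcal T$, where $C$ depends only on $d,\beta,h$. Choose $\eta$ small and $L$ large, and then choose $\delta$ as in Step 1. This contradicts $\mathcal T>0$. Proposition B follows, and the proofs of Theorems 1 and 2 are complete. ∎

## References

1. P. Caputo, F. Martinelli, *Phase ordering after a deep quench: the stochastic Ising and hard core gas models on a tree*, Probab. Theory Related Fields 136 (2006), 37–80; arXiv:math/0412450.
2. R. Gheissari, A. Sly, Y. Sohn, *Rapid phase ordering for Ising and Potts dynamics on random regular graphs*, arXiv:2505.15783.
3. Z. Li, A. Sly, *Improved rapid phase ordering for Ising dynamics on random regular graphs*, arXiv:2610.27673.
4. V. Paliy, Y. Sohn, *Rapid mixing within a phase for Ising models*, arXiv:2610.23777.
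5. A. Galanis, D. Štefankovič, *Low-temperature sampling via equilibrium disagreements*, arXiv:2611.08416.
6. R. Gheissari, A. Sly, *Rapid phase ordering of Ising dynamics on $\mathbb Z^2$*, arXiv:2605.08052.
7. T. Liggett, *Interacting Particle Systems*, Springer, 1985.
8. M. Lücke, J. Heitzig, P. Koltai, N. Molkenthin, S. Winkelmann, *Large population limits of Markov processes on random networks*, arXiv:2210.02934.
9. Á. Backhausz, B. Szegedy, B. Virág, *Ramanujan graphings and correlation decay in local algorithms*, Random Structures Algorithms 47 (2015).
10. D. Gamarnik, M. Sudan, *Limits of local algorithms over sparse random graphs*, arXiv:1304.1831.
11. B. Huang, M. Sellke, *Strong low degree hardness for stable local optima in spin glasses*, preprint, 2025.
12. K. Liu, S. Mohanty, P. Raghavendra, A. Rajaraman, D. X. Wu, *Locally stationary distributions: a framework for analyzing slow-mixing Markov chains*, arXiv:2405.20849.
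13. C. D. Howard, *Zero-temperature Ising spin dynamics on the homogeneous tree of degree three*, J. Appl. Probab. 37 (2000).
14. H.-O. Georgii, *Gibbs Measures and Phase Transitions*, 2nd ed., De Gruyter, 2011.
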